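\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\G}{\Gamma}
\renewcommand{\L}{\Lambda}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\tcQ}{\widetilde{\mathcal{Q}}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\Tr}{\operatorname{Tr}}
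\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\supp}{\operatorname{supp}}

\title{On regular subfactors of group von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\G$ be an irreducible lattice in a product of at least two simple Lie groups, one of which has property (T). We prove that every regular subfactor of $\cL(\G)$ is finite dimensional or of finite index. No relation between the subfactor and the group is assumed. This settles the non-simple case of a question of Alekseev and Brugger.

We also prove that no amplification of $\cL(\G)$ is the cocycle crossed product of an infinite dimensional algebra by an infinite group. Together with a recent theorem on twisted group factors, this gives II$_1$ factors that are not cocycle crossed products by any infinite group, as conjectured by Fern\'andez Quero, Ioana and Tan.
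\end{abstract}

\maketitle

\section{Introduction}

A normal subgroup $\Sigma$ of a discrete group $\G$ gives a von Neumann subalgebra $\cL(\Sigma)\subset\cL(\G)$ which is invariant under conjugation by $\G$. In particular $\cL(\Sigma)$ is \emph{regular}: the unitaries of $\cL(\G)$ that normalize it generate $\cL(\G)$. Invariance describes the position of a subalgebra relative to the group. Regularity does not mention the group, and it is the notion of normality that belongs to the factor itself. Tensor factors and base algebras of crossed product decompositions are regular, for example.

Margulis' Normal Subgroup Theorem \cite{Mar} says that a non-trivial normal subgroup of a center-free irreducible higher rank lattice has finite index. Alekseev and Brugger asked whether the same dichotomy holds for the regular subfactors of $\cL(\G)$ \cite[Question 3.4]{AB}. Our main result answers this when the ambient group is a product.

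\begin{thm}\label{thm:main}
Let $G$ be a connected semisimple Lie group with trivial center and no compact factors. Assume that $G$ is not simple and that at least one of its simple factors has property (T). Let $\G<G$ be an irreducible lattice. Then every regular subfactor of $\cL(\G)$ is finite dimensional or has finite index.
\end{thm}

The first alternative cannot be improved, since unital matrix subalgebras of a II$_1$ factor are regular. The theorem applies as soon as $G$ is not simple and has a factor of real rank at least two, for instance to $\G={\rm PSL}_n(\mathbb Z[\sqrt2])$, $n\ge3$.

Earlier results assume that the lattice normalizes the subalgebra. For simple $G$, Alekseev and Brugger \cite{AB} proved that non-trivial $\G$-invariant subfactors have finite index. Kalantar and Panagopoulos \cite{KP} proved that, when all simple factors of $G$ have higher rank, the $\G$-invariant subalgebras are exactly those given by normal subgroups. This has since been extended to many other groups, see e.g.\ \cite{AJ,CDS}. Theorem~\ref{thm:main} also implies that $\cL(\G)$ is prime. For products of rank one groups, primeness is due to Drimbe, Hoff and Ioana \cite{DHI}, whose methods rely on negative curvature.

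Most of the work goes into the following statement about crossed products.

\begin{thm}\label{thm:crossed}
Let $\G$ be as in Theorem~\ref{thm:main} and let $t>0$. Suppose that $\cL(\G)^t$ is the crossed product $B\rtimes\L$ of a tracial von Neumann algebra $B$ by a trace preserving cocycle action of a countably infinite group $\L$. Then $B$ is finite dimensional.
\end{thm}

Fern\'andez Quero, Ioana and Tan recently constructed II$_1$ factors without non-trivial crossed product decompositions. They conjectured that some separable II$_1$ factor is not even a cocycle crossed product by an infinite group \cite[Conjecture 1.4]{FIT}. The decompositions with finite dimensional $B$ are amplified twisted group factors, and for property (T) lattices these are determined in the preprints \cite{OAIa,OAIb}. The conjecture follows.

\begin{cor}\label{cor:FIT}
Let $\G$ be as in Theorem~\ref{thm:main}, and assume that $G$ has property (T). If $t>0$ is not an integer, then $\cL(\G)^t$ is not isomorphic to $B\rtimes\L$ for any trace preserving cocycle action of a countably infinite group $\L$ on a tracial von Neumann algebra $B$.
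\end{cor}

This corollary is the only place where we rely on \cite{OAIa,OAIb}.

A decomposition $\cL(\G)=B\rtimes\L$ gives an embedding of $\cL(\G)$ into $\cL(\G)\ot\cL(\L)$, the comultiplication used by Popa and Vaes \cite{PV}. We regard it as a self-coupling of $\G$ in the sense of von Neumann equivalence \cite{IPR}. As in Furman's work on measure equivalence \cite{Fur}, the task is to identify this self-coupling.

Write $G=G_1\times\dots\times G_k$ with each $G_i$ simple. For $I\subset\{1,\dots,k\}$, let $x_I$ be the projection of $x\in G$ to $G_I=\prod_{i\in I}G_i$. Given an action of $\G$ on a topological space, a point $\xi$ is \emph{$I$-continuous} if $\gamma_n\xi\to\xi$ whenever $(\gamma_n)_I\to e$. It is \emph{continuous} if this holds for some proper subset $I$, possibly empty (cf.\ \cite{Sha,BS}). Von Neumann algebras are given the strong operator topology.

\begin{defn}\label{def:coupling}
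Let $Q$ be a tracial von Neumann algebra with separable predual, and let $\pi$ be a homomorphism from $\G$ to the unitary group of $\cQ=\cL(\G)\ot Q$. On $\cM=\bB(\ell^2\G)\ot Q$ we have two commuting actions of $\G$,
\[
\alpha_\gamma=\Ad\pi(\gamma),\qquad \beta_g=\Ad(\rho_g\otimes1),
\]
where $\rho$ is the right regular representation. Note that $\cM^\beta=\cQ$. We call $\pi$ a \emph{coupling} if $\sum_\gamma\alpha_\gamma(e')=1$ for some positive $e'\in\cM$. A coupling is \emph{irreducible} if the $\alpha$-continuous elements of $\cM^\beta$ and the $\beta$-continuous elements of $\cM^\alpha$ are scalars.
\end{defn}

We show that irreducible couplings come from measurable cocycles. Property (T) is not needed here. We denote by $u_g$ the canonical unitaries of $\cL(\G)$.

\begin{thm}\label{thm:classical}
Let $\G$ be an irreducible lattice in a non-simple connected semisimple Lie group $G$ with trivial center and no compact factors. Let $\pi$ be an irreducible coupling, and assume that $Q$ is a factor. Then, after conjugating $\pi$ by a unitary of $\cQ$,
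\[
\pi(\gamma)=\sum_{g\in\G}u_g\otimes p_g(\gamma)\,r(\gamma)\qquad(\gamma\in\G),
\]
where $r\colon\G\to\mathcal U(Q)$ is a homomorphism normalizing an abelian von Neumann subalgebra $A\subset Q$, and each $(p_g(\gamma))_{g}$ is a partition of unity by projections of $A$.
\end{thm}

The proof has two steps. The first is a count of ranks, which shows that a simple factor of $G$ can send Fourier coefficients to infinity in only one simple factor of the target. Reading boundary data from Fourier coefficients goes back to \cite{Oza,BIP}, and a count of Cartan gaps is also part of the strategy described in the introduction of \cite{OAIa}. In the second step, the remaining factors produce operator valued matrix coefficients. The failure of these to commute is measured by an invariant bicharacter, and therefore by a normal abelian subgroup. This idea comes from the work of Etingof and Gelaki on isocategorical finite groups \cite{EG}. Character rigidity then leads from Theorem~\ref{thm:classical} to Theorem~\ref{thm:crossed}.

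We end the introduction with two limits of the paper. The second step needs two commuting simple factors, so the question of Alekseev and Brugger remains open for simple $G$, which is the case they concentrate on. Also, we do not treat general regular subalgebras with diffuse center, because they need not come from a group action.

\section{Crossed products and couplings}

In this section $\G<G$ is as in Theorem~\ref{thm:classical}, and $M=\cL(\G)$. For a non-empty proper subset $I$, the projection $\G\to G_I$ is injective and has dense image.

\subsection{Continuous vectors}
The $I$-continuous vectors of a unitary representation of $\G$ form a closed invariant subspace, on which the representation extends continuously to $G_I$. The following standard remark explains their role.

\begin{rem}\label{rem:induce}
View the elements of an induced representation, or of an induced von Neumann algebra, as functions on $G$ with $F(x\gamma)=\gamma^{-1}F(x)$. Suppose that $F$ is fixed by $G_i$. After convolution on the left, $F$ is norm continuous and still fixed by $G_i$. Then $F(e)$ is $I$-continuous for the complement $I$ of $\{i\}$, and it determines $F$ by density. So if all continuous vectors (or elements) are $\G$-invariant, then all $G_i$-invariant ones in the induced object are constant functions with $\G$-invariant value.
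\end{rem}

We let $\G$ act on every $M$-bimodule by $\xi\mapsto u_\gamma\xi u_\gamma^*$.

\begin{prop}\label{prop:cont}
For every von Neumann subalgebra $D\subset M$, the continuous vectors of $L^2\langle M,e_D\rangle$ are $M$-central. The same holds in any $M$-bimodule spanned by sub-bimodules that embed into bimodules of this form.
\end{prop}

\begin{proof}
Fix a non-empty proper subset $I$. We first note that an $I$-continuous element $y\in L^1(M)$ is a scalar. Indeed, let $g\ne e$. Since $G_I$ is connected and center-free, the set $\{\gamma g\gamma^{-1}:\gamma_I\in O\}$ is infinite for every neighborhood $O$ of $e$. The Fourier coefficients of $y$ vanish at infinity, so the one at $g$ must be zero.

Let $\mathcal C\subset L^2\langle M,e_D\rangle$ be the space of $I$-continuous vectors. It is stable under adjoints and under Lipschitz functional calculus of self-adjoint elements. Its bounded elements thus form a dense $*$-algebra. Hence $\mathcal C=L^2(\cS)$ for a possibly non-unital von Neumann subalgebra $\cS$ on which $\Tr$ is semifinite, and $G_I$ acts on $\cS$ preserving $\Tr$. For $a,b\in\mathcal C$, the functional $x\mapsto\Tr(abx)$ on $M$ is an $I$-continuous element of $L^1(M)$. So it equals $\Tr(ab)\tau$.

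Let $a_1,\dots,a_n\in\cS\cap\mathcal C$ be orthonormal, and let $x_1,\dots,x_n\in M$. Since $\|a\hat1\|^2=\Tr(e_Da^*ae_D)\le\|a\|_2^2$ for all $a\in\langle M,e_D\rangle$, we get
\[
\Big\|\sum_ia_i^*\hat x_i\Big\|^2\le\Big\|\sum_ia_i^*x_i\Big\|_2^2=\sum_{i,j}\Tr(a_ia_j^*x_jx_i^*)=\sum_i\|x_i\|_2^2 .
\]
Therefore $\sum_ia_i^*a_i\le1$. Taking $n=1$, we see that all non-zero projections of $\cS$ have trace at least one. So $\cS$ is a direct sum of type I factors. If $(e_{ij})_{i,j\le n}$ are matrix units with $\Tr(e_{11})=c<\infty$, then the choice $a_i=c^{-1/2}e_{i1}$ gives $n\le c$. Thus all summands are finite dimensional. The connected group $G_I$ preserves each summand, and it has no non-trivial continuous homomorphism to a compact group. Hence it acts trivially on $\mathcal C$.

For the last assertion, project a continuous vector $\xi$ to each of the given sub-bimodules. It follows that $u_\gamma\xi u_\gamma^*-\xi$ is orthogonal to all of them.
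\end{proof}

\subsection{The coupling of a crossed product}\label{sec:cp}
Suppose that $M^t=B\rtimes\L$ is a cocycle crossed product, with canonical unitaries $v_h$, $h\in\L$, and that $B$ is diffuse. After tensoring with a matrix algebra we may assume $t\ge1$, and we identify $M$ with $pM^tp$ for a projection $p\in B$. Put $M_h=pBv_hp$. For a subgroup $C\le\L$, let $M_C$ be the von Neumann algebra spanned by the $M_h$, $h\in C$. Let $P_h$ be the projection of $L^2(M)$ onto the closure of $M_h$, and put
\[
U=\sum_{h\in\L}P_h\otimes\lambda_h,\qquad\Delta(x)=U(x\otimes1)U^*\quad(x\in M).
\]
Then $\Delta(x)=x\otimes\lambda_h$ for $x\in M_h$, so $\Delta$ embeds $M$ into $M\ot\cL(\L)$. The rule $bv_h\mapsto bv_h\otimes\lambda_h$ extends $\Delta$ to $M^t$.

\begin{lem}\label{lem:central}
\begin{enumerate}
\item If $\L$ is icc, then $\Delta(M)'\cap(M\ot\cL(\L))=\bC1$.
\item If $M\ot\bB(\ell^2\L)$ has a $\Delta(M)$-central state, then $\L$ is amenable. If it has a normal one, then $\L$ is finite.
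\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\sum_hx_h\otimes\lambda_h$ commutes with $\Delta(M^t)$, then $h\mapsto\|x_h\|_2$ is a square summable class function. So only $x_e$ is non-zero, and it is central. This proves the claim for $M^t$, and we cut down by $\Delta(p)=p\otimes1$.

(2) Let $\varphi$ be such a state. Choose finitely many partial isometries $a_i\in M^t$ with $a_1=p$, $a_i^*a_i\le p$ and $\sum_ia_ia_i^*=1$. Then $T\mapsto\sum_i\varphi(\Delta(a_i)^*T\Delta(a_i))$ is a non-zero $\Delta(M^t)$-central positive functional on $M^t\ot\bB(\ell^2\L)$. Its restriction to $1\otimes\ell^\infty(\L)$ is translation invariant, and it is normal if $\varphi$ is.
\end{proof}

\begin{prop}\label{prop:coupling}
If $\L$ is icc, then $\pi(\gamma)=\Delta(u_\gamma)$ is an irreducible coupling with $Q=\cL(\L)$.
\end{prop}

\begin{proof}
Let $J$ be the canonical conjugation of $L^2(M)$, and $j$ the complex conjugation of $\ell^2\L$. The formula $\kappa(T)=(J\otimes j)U^*TU(J\otimes j)$ defines a conjugate-linear automorphism of $\cM$. For $x\in M_h$ we have $U^*(JxJ\otimes1)U=JxJ\otimes\lambda_h$. Hence $\kappa$ exchanges $\Delta(x)$ and $JxJ\otimes1$ for all $x\in M$, so it exchanges $\alpha$ and $\beta$. The $\beta$-translates of the projection onto $\delta_e$ sum to $1$. Thus $\pi$ is a coupling, and it suffices to show that the $\alpha$-continuous elements of $\cQ$ are scalars.

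View $L^2(\cQ)$ as an $M$-bimodule through $\Delta$ on both sides. It is spanned by the cyclic bimodules generated by the vectors $1\otimes\lambda_h$. If $C$ is the centralizer of $h$, then
\[
\langle\Delta(x)(1\otimes\lambda_h)\Delta(y),1\otimes\lambda_h\rangle=\tau(E_{M_C}(x)y)\qquad(x,y\in M).
\]
So the cyclic bimodule of $1\otimes\lambda_h$ is $L^2\langle M,e_{M_C}\rangle$. We conclude by Proposition~\ref{prop:cont} and Lemma~\ref{lem:central}(1).
\end{proof}

\section{Separating the simple factors}\label{sec:sep}

In this section $G=G_1\times\dots\times G_k$ is any connected semisimple Lie group with trivial center and no compact factors, $\G<G$ is any lattice, and $\pi$ is any coupling. We will need reducible lattices in the proof of Theorem~\ref{thm:main}.

\subsection{Equivariant maps}
Let $\tM$ be the algebra of essentially bounded functions $F\colon G\to\cM$ with $F(x\gamma)=\alpha_\gamma^{-1}(F(x))$. We write $\alpha$ also for the action of $G$ on $\tM$ by left translation, and we let $\beta$ act pointwise. The element $e'$ of Definition~\ref{def:coupling} gives a $G$-equivariant ucp map
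\begin{equation}\label{eq:proper}
L^\infty(G)\to\tM,\qquad f\mapsto\Big(x\mapsto\sum_\gamma f(x\gamma)\alpha_\gamma(e')\Big).
\end{equation}

Put $X=G/\G$. A Borel section of $G\to X$ identifies $\tM$ with $L^\infty(X)\ot\cM$. Set
\[
\tQ=L^\infty(X)\ot Q,\qquad\tcQ=\tM^\beta=L^\infty(X)\ot\cQ,\qquad K=L^2(\tcQ).
\]
Then $\tM\subset\bB(K)$ is the commutant of the right action of $\tQ$. We have $\beta_g=\Ad\rho_g$, where $\rho_g$ is right multiplication by $u_g^*$. Also $\alpha_x=\Ad L_x$ for the continuous unitary representation $L_x=w_x\iota_x$ of $G$. Here $\iota_x$ is the translation on $X$, and $w_x\in\tcQ$ is the unitary obtained by applying $\pi$ to the cocycle of the section. The $L_x$ commute with the $\rho_g$ and normalize the right action of $\tQ$.

Let $e_g\in\tM$ be the projection onto the Fourier coefficient of index $g^{-1}$, so that $\beta_h(e_g)=e_{hg}$. We call a finite sum $\sum_g a_gu_g$ with $a_g\in\tQ$ a \emph{polynomial}. By Kaplansky's theorem, every unitary of $\tcQ$ is an $L^2$-limit of contractive polynomials.

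Let $Y$ be a second countable locally compact $\G$-space. An \emph{equivariant map} on $Y$ is a completely positive contraction $\Phi\colon C_0(Y)\to\tM$ with $\beta_g\Phi(f)=\Phi(gf)$. We extend $\Phi$ to bounded Borel functions, and we say that it \emph{charges} an invariant Borel set $Y'$ if $\Phi(1_{Y'})\neq0$. Since $\Phi(1_{Y'})\in\tcQ$, this means that the measure $\langle\Phi(\cdot)\hat1,\hat1\rangle$ does not vanish on $Y'$.

We write $(\cK,\Pi,V)$ for the minimal Stinespring dilation, so $\Phi=V^*\Pi(\cdot)V$. The commutant of the range of $\Phi$ acts normally on $\cK$, commuting with $\Pi$. It contains the right action of $\tQ$, and it contains $L_z$ whenever $\alpha_z\Phi=\Phi$. The $\rho_g$ lift to unitaries of $\cK$ that are covariant with $\Pi$. We keep the same names for all these lifts. They are intertwined by $V$.

\begin{lem}\label{lem:amen}
Let $T<G$ be a closed amenable subgroup, and let $\Phi$ be a non-zero equivariant map on $Y=G/T$. If $Z<G$ is a closed subgroup with $\alpha_z\Phi=\Phi$ for all $z\in Z$, then $Z$ is amenable.
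\end{lem}

\begin{proof}
The action of $\G$ on $Y$ is topologically amenable \cite{ADR}. So there are Borel maps $\zeta_n$ from $Y$ to the unit sphere of $\ell^2\G$ with $\|\lambda_g\zeta_n(y)-\zeta_n(gy)\|\to0$ for all $g$ and $y$. The isometries
\[
V_n=\sum_{h\in\G}\Pi\big(\zeta_n(\cdot)(h)\big)\otimes\delta_h\colon\cK\to\cK\otimes\ell^2\G
\]
commute with $\tQ$ and $L_Z$, and $V_n\rho_g-(\rho_g\otimes\lambda_g)V_n\to0$ strongly. By Fell absorption, $\tQ\otimes1$ and the $\rho_g\otimes\lambda_g$ generate a normal right action $\mathsf R$ of $\tcQ$ on $\cK\otimes\ell^2\G$. The vectors $\eta_n=V_nV\hat1$ all have the same non-zero norm $c$, and $\|V_nV\hat w-\mathsf R(w)\eta_n\|\to0$ for every polynomial $w$.

As a normal module over the von Neumann algebra generated by the right action of $\tQ$ and by $L_Z$, the space $\cK$ admits an isometric embedding $O$ into a multiple of $K$. For $a\in\tM$ put
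\[
\tilde a=\sum_{h\in\G}\rho_h\,O^*(a\otimes1)O\,\rho_h^*\otimes|\delta_h\rangle\langle\delta_h| .
\]
The map $a\mapsto\tilde a$ is ucp, its range commutes with $\mathsf R(\tcQ)$, and it intertwines $\alpha_z$ with $\Ad(L_z\otimes1)$. Let $\varphi(a)=c^{-2}\lim_n\langle\tilde a\eta_n,\eta_n\rangle$, along a free ultrafilter.

Fix $z\in Z$ and $\varepsilon>0$. We have $L_z^*\hat1=\hat w_{z^{-1}}$. Choose a contractive polynomial $w$ with $\|w-w_{z^{-1}}\|_2<\varepsilon$. Then $\|(L_z^*\otimes1)\eta_n-\mathsf R(w)\eta_n\|<\varepsilon$ for large $n$. In particular the contraction $\mathsf R(w)$ almost preserves the norm of $\eta_n$, so $\mathsf R(w)^*\mathsf R(w)\eta_n$ is close to $\eta_n$. As $\tilde a$ commutes with $\mathsf R(w)$, letting $\varepsilon\to0$ gives $\varphi(\alpha_z(a))=\varphi(a)$. Composing $\varphi$ with \eqref{eq:proper}, we obtain a $Z$-invariant mean on $L^\infty(G)$. Hence $Z$ is amenable.
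\end{proof}

Next, let $P\le G$ be a parabolic subgroup, possibly $G$ itself, acting by isometries on a symmetric space $D$, possibly a point. Put $\cF=G/P$ and $Y=G\times_PD$. A Borel section of $G\to\cF$ with relatively compact range identifies $Y$ with $\cF\times D$. The action becomes $g(b,d)=(gb,\ell(g,b)d)$, for a cocycle $\ell$ of isometries.

Let $\Phi$ be an equivariant map on $Y$. Its \emph{marginal} is its restriction to $C(\cF)$, and we now let $(\cK,\Pi,V)$ be the dilation of the marginal. Bounded Borel functions $F$ on $Y$ act on $\cK\otimes L^2(D)$ by $M_F=\int d\Pi(b)\otimes F(b,\cdot)$. This representation is covariant for the unitaries
\[
\tilde\rho_g=(\rho_g\otimes1)\int d\Pi(b)\otimes\ell(g,b).
\]
A \emph{section} is a bounded operator $x\colon K\to\cK\otimes L^2(D)$ that commutes with the right action of $\tQ$ and satisfies $x\rho_g=\tilde\rho_gx$. If the marginal is fixed by $\alpha_z$, then $z\cdot x=(L_z\otimes1)xL_z^*$ is again a section.

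\begin{lem}\label{lem:section}
Let $Z<G$ be a closed connected non-compact simple subgroup which fixes the marginal of $\Phi$. Suppose that for some $F\in C_c(Y)$, the number $\langle\alpha_z\Phi(F)\hat1,\hat1\rangle$ does not tend to $0$ as $z\to\infty$ in $Z$. Then there is a non-zero $Z$-invariant section. Consequently there is a non-zero $Z$-invariant equivariant map on $Y$.
\end{lem}

\begin{proof}
For sections $x,y$ we have $x^*y\in\tcQ$ and $(z\cdot x)^*(z\cdot y)=\alpha_z(x^*y)$. So $Z$ acts by a continuous unitary representation on the completion of the space of sections for the norm $\|x\hat1\|=\tau(x^*x)^{1/2}$. The contractive sections form a closed convex subset of this completion.

For $d\in D$, let $v_d\in L^2(D)$ be the normalized indicator function of the unit ball around $d$. Let $(\cK',\Pi',V)$ be the dilation of $\Phi$ itself. It contains $\cK$, and the projection $P_\cK$ onto $\cK$ commutes with $\Pi'(C(\cF))$, with $\tQ$ and with the $\rho_g$. Since $\ell(g,b)v_d=v_{\ell(g,b)d}$, the operator
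\[
x=(P_\cK\otimes1)\Big(\int d\Pi'(b,d)\otimes v_d\Big)V
\]
is a contractive section. For $v\in L^2(D)$ put $F_v(b,d)=\langle v_d,v\rangle$. Then
\[
\langle(z\cdot x)\hat1,V\hat1\otimes v\rangle=\langle\alpha_z\Phi(F_v)\hat1,\hat1\rangle .
\]
If $v$ is a large multiple of the indicator function of a large ball, then $F_v\ge|F|$. So $z\cdot x$ does not tend weakly to $0$. By the Howe--Moore theorem \cite{HM}, the projection $x_0$ of $x$ onto the $Z$-invariant vectors is non-zero. It lies in the closed convex hull of $Z\cdot x$, so it is a contractive section. The map $F\mapsto x_0^*M_Fx_0$ proves the last assertion.
\end{proof}

\subsection{Counting ranks}
Let $S$ be the symmetric space of $G$, with base point $o$, and let $\bar S$ be its maximal Satake--Furstenberg compactification. We use the following facts \cite{GJT}.
\begin{itemize}
\item $\bar S$ is the product of the compactifications of the simple factors. Its $G$-orbits $S_\Theta$ are indexed by the sets $\Theta$ of simple roots, $S_\emptyset=S$, and the closure of $S_\Theta$ is $\bigcup_{\Theta'\supset\Theta}S_{\Theta'}$.
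\item Point stabilizers are amenable. Each $S_\Theta$ has the form $G\times_PD$ as above, with a projection $p_\Theta$ to a flag variety $\cF_\Theta$.
\item If a net $g_no$ converges to $y\in S_\Theta$ and $h\in G$, then all cluster points of $g_nho$ lie in $S_\Theta$, in the fibre of $p_\Theta$ through $y$.
\end{itemize}
Our basic equivariant map on $\bar S$ is $E(f)=\sum_{g\in\G}f(go)e_g$.

\begin{lem}\label{lem:flag}
Let $\mathfrak U$ be an ultrafilter on $G$, and let $\Phi=\lim_{x\to\mathfrak U}\alpha_x\circ E$ in the point-ultraweak topology on $C(\bar S)$. If $z\in G$ commutes with $\mathfrak U$-almost every $x$, then $\alpha_z$ fixes the marginal of the restriction of $\Phi$ to each $S_\Theta$.
\end{lem}

\begin{proof}
Let $F=1_{S_\Theta}\cdot(f\circ p_\Theta)$ with $f\in C(\cF_\Theta)$. The projections $e_g$ define a representation of $\ell^\infty(\G)$ on the Hilbert space ultrapower $K^{\mathfrak U}$. Extend it to the bounded Baire functions on the Stone--\v Cech compactification of $\G$. Pull $F$ back to this compactification along $g\mapsto go$, and let $\mathsf F$ be the resulting operator on $K^{\mathfrak U}$. By the third fact above, the pull-back is invariant under right translations. So $\mathsf F$ commutes with left multiplication by polynomials. It also commutes with $\iota=\iota_{z^{-1}}$.

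For $\xi\in\tcQ$ put $\xi'=(L_x^*\xi)_x\in K^{\mathfrak U}$. This vector is represented by a family in $\tcQ$ bounded by $\|\xi\|$. For $\xi,\eta\in\tcQ$ we have
\[
\langle\Phi(F)\xi,\eta\rangle=\langle\mathsf F\xi',\eta'\rangle,\qquad
\langle\alpha_z\Phi(F)\xi,\eta\rangle=\langle\mathsf Fw_{z^{-1}}\iota\xi',w_{z^{-1}}\iota\eta'\rangle .
\]
Indeed, these formulas hold for continuous functions in place of $F$, the second one because $zx=xz$. They extend to Borel functions. Since the families are bounded, replacing $w_{z^{-1}}$ by an $L^2$-close contractive polynomial $w$ changes the last expression by an arbitrarily small amount. It becomes $\langle\mathsf F\iota\xi',w^*w\iota\eta'\rangle$, which is close to $\langle\mathsf F\iota\xi',\iota\eta'\rangle=\langle\mathsf F\xi',\eta'\rangle$.
\end{proof}

To distinguish the two roles of $G$, we write $H_J$ for the group $G_J$ when it is related to $\beta$. Given a unitary representation $(\sigma,\cH_\sigma)$ of $H_J$, a \emph{$\sigma$-section} is a bounded operator $x\colon K\to K\otimes\cH_\sigma$ that commutes with the right action of $\tQ$ and satisfies $x\rho_g=(\rho_g\otimes\sigma(g_J))x$ for $g\in\G$. The group $G$ acts on $\sigma$-sections by $y\cdot x=(L_y\otimes1)xL_y^*$. We say that $G_i$ is \emph{tight in $H_J$} if it fixes a non-zero section of the regular representation of $H_J$.

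\begin{prop}\label{prop:tight}
For every $i$ there is an index $j(i)$ such that $G_i$ is tight in $H_J$ for every non-empty $J$ not containing $j(i)$.
\end{prop}

\begin{proof}
Enumerate the simple roots as $\chi_1,\dots,\chi_d$, where $\chi_1$ is a root of $G_i$. For $0\le m\le d$, let $Z_m$ be the semisimple subgroup generated by the root subgroups of $\pm\chi_{m+1},\dots,\pm\chi_d$. Thus $Z_0=G$. Let $a_m(t)$ be a non-trivial one-parameter subgroup of the split torus which lies in the simple factor of $Z_{m-1}$ containing the root $\chi_m$, and which commutes with $Z_m$. Fix an ultrafilter on $\mathbb R$ tending to $+\infty$, and define unital equivariant maps on $\bar S$ by
\[
\Phi_0=E,\qquad\Phi_m=\lim_{t}\alpha_{a_m(t)}\circ\Phi_{m-1}.
\]
Then $\Phi_m$ is the limit of $\alpha_x\circ E$ along an ultrafilter carried by the products $a_m(t_m)\cdots a_1(t_1)$. These commute with $Z_m$. By Lemma~\ref{lem:flag}, the marginals of $\Phi_m$ on all orbits are $Z_m$-invariant.

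Let $n_m$ be the least cardinality of a set $\Theta$ such that $\Phi_m$ charges $S_\Theta$. We claim that $n_m>n_{m-1}$. The map $\Phi_{m-1}$ is concentrated on the closed set $C=\bigcup_{|\Theta|\ge n_{m-1}}S_\Theta$, and so $\Phi_m$ is too. Let $|\Theta|=n_{m-1}$. The orbit $S_\Theta$ is open in $C$. If $\Phi_m$ charged it, then Lemma~\ref{lem:section} would apply to the restriction of $\Phi_{m-1}$ to $S_\Theta$ and to the simple factor $Z$ of $Z_{m-1}$ containing $a_m$. We would get a non-zero $Z$-invariant equivariant map on $S_\Theta$, which contradicts Lemma~\ref{lem:amen}. This proves the claim.

Since $n_0=0$ and $n_d\le d$, we must have $n_1=1$. So $\Phi_1$ charges $S_{\{\chi\}}$ for some simple root $\chi$. Let $G_{j(i)}$ be the simple factor of which $\chi$ is a root. If $j(i)\notin J$, then $S_{\{\chi\}}$ projects into the symmetric space $D$ of $H_J$. Hence the push-forward of $E$ to $D$ satisfies the hypothesis of Lemma~\ref{lem:section}, with $P=G$ and $Z=G_i$. Here $\cK=K$, and $L^2(D)$ is a subrepresentation of $L^2(H_J)$. The lemma gives the required section.
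\end{proof}

\section{Irreducible couplings}

In this section we prove Theorem~\ref{thm:classical}, and we keep its assumptions. Irreducibility is used through two observations. First, by Remark~\ref{rem:induce},
\begin{equation}\label{eq:erg1}
\text{every element of $\tcQ$ fixed by some $G_i$ is a scalar.}
\end{equation}
Second, let $\sigma$ be a unitary representation of a simple factor $H_l$. Then
\begin{equation}\label{eq:erg2}
\begin{gathered}
\text{every $T\in\tM\ot\bB(\cH_\sigma)$ fixed by all $\alpha_y\otimes\id$ and all $\beta_g\otimes\Ad\sigma(g_l)$}\\
\text{belongs to $1\otimes\sigma(H_l)'$.}
\end{gathered}
\end{equation}
Indeed, the slices of $T$ are constant functions with values in $\cM^\alpha$, and they are $\{l\}$-continuous for $\beta$. Since $k\ge2$, they are scalars. Finally, $\G$ projects densely to $H_l$.

\begin{prop}\label{prop:comm}
Suppose that some $G_i$ is tight in $H_l$. Then there are a continuous homomorphism $\theta_l\colon G\to H_l$ with dense image and a non-degenerate $*$-homomorphism $\Psi_l\colon C_0(H_l)\to\tM$ such that
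\[
\beta_g\Psi_l(f)=\Psi_l\big(f(g_l^{-1}\,\cdot\,)\big),\qquad\alpha_y\Psi_l(f)=\Psi_l\big(f(\,\cdot\,\theta_l(y))\big)
\]
for $g\in\G$ and $y\in G$. Every simple factor of $G$ that is tight in $H_l$ lies in the kernel of $\theta_l$.
\end{prop}

\begin{proof}
Write $H=H_l$. Let $\lambda$ be its regular representation, $\cL(H)=\lambda(H)''$, and $\Delta_H$ the comultiplication of $\cL(H)$.

For a separable unitary representation $\sigma$ of $H$, let $\cE_\sigma$ be the space of $G_i$-invariant $\sigma$-sections. For $x,x'\in\cE_\sigma$ the operator $x^*x'$ is a scalar, by \eqref{eq:erg1}. So $\cE_\sigma$ is a Hilbert space, $G$ acts on it by a continuous unitary representation $\hat\sigma$, and
\[
W_\sigma\colon K\otimes\cE_\sigma\to K\otimes\cH_\sigma,\qquad\xi\otimes x\mapsto x\xi,
\]
is an isometry. Its matrix entries lie in $\tM$, and
\begin{equation}\label{eq:W}
(\beta_g\otimes\id)(W_\sigma)=(1\otimes\sigma(g_l)^*)W_\sigma,\qquad(\alpha_y\otimes\id)(W_\sigma)=W_\sigma(1\otimes\hat\sigma(y)).
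\end{equation}
The construction is natural: an intertwiner $T\colon\sigma\to\sigma'$ induces a map $\hat T\colon\cE_\sigma\to\cE_{\sigma'}$ with $(1\otimes T)W_\sigma=W_{\sigma'}(1\otimes\hat T)$, and $T\mapsto\hat T$ respects adjoints.

\smallskip\noindent\emph{Step 1: $W=W_\lambda$ is unitary.}
By \eqref{eq:erg2} and \eqref{eq:W}, we have $W_\sigma W_\sigma^*=1\otimes q_\sigma$ for a projection $q_\sigma$. By naturality, $q=q_\lambda$ is a central projection of $\cL(H)$, and $q_\sigma=\sigma(q)$ whenever $\sigma$ is contained in a multiple of $\lambda$. Tightness says that $q\ne0$.

Let $\sigma_0$ be the restriction of $\lambda$ to the range of $q$. Then $W_{\sigma_0}$ is unitary. In leg notation, $(W_{\sigma_0})_{12}$ carries the $G_i$-invariant sections of the multiple $1_{\cE_{\sigma_0}}\otimes\lambda$ of $\lambda$ onto those of $\sigma_0\otimes\lambda$. It commutes with $1\otimes1\otimes q$. Hence $q_{\sigma_0\otimes\lambda}=1\otimes q$, that is,
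\[
\Delta_H(q)(q\otimes1)=q\otimes q .
\]
So $\phi\cdot q=\phi(e)q$ for every matrix coefficient $\phi$ of $\sigma_0$, where the dot is the action of the Fourier algebra on $\cL(H)$. It follows that the support of $q$ is contained in $\ker\sigma_0$ \cite[Chapter 4]{Eym}. This kernel is a proper normal subgroup of $H$, so it is trivial. An element of $\cL(H)$ supported at $e$ is a scalar \cite[Chapter 4]{Eym}, and thus $q=1$.

\smallskip\noindent\emph{Step 2: the entries of $W$ commute.}
For multiples $\sigma,\sigma'$ of $\lambda$, the unitaries $(W_\sigma)_{12}(W_{\sigma'})_{13}$ and $(W_{\sigma'})_{13}(W_\sigma)_{12}$ transform in the same way under \eqref{eq:W}. By \eqref{eq:erg2}, there is a unitary $R_{\sigma,\sigma'}$ on $\cH_\sigma\otimes\cH_{\sigma'}$, commuting with $(\sigma\otimes\sigma')(H)$, such that
\[
(W_\sigma)_{12}(W_{\sigma'})_{13}=(R_{\sigma,\sigma'})_{23}\,(W_{\sigma'})_{13}(W_\sigma)_{12}.
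\]
By naturality, $R=R_{\lambda,\lambda}$ lies in $\cL(H)\ot\cL(H)$, and $R_{\sigma,\sigma'}=(\sigma\otimes\sigma')(R)$. The columns of the unitary $W_{12}W_{13}$ form an orthonormal basis of $\cE_{\lambda\otimes\lambda}$, so we may take $W_{\lambda\otimes\lambda}=W_{12}W_{13}$. Now
\[
W_{12}W_{13}W_{14}=R_{34}R_{24}\,W_{14}W_{12}W_{13}=R_{23}R_{24}\,W_{13}W_{14}W_{12}.
\]
This gives $(\Delta_H\otimes\id)(R)=R_{23}R_{13}$ and $(\id\otimes\Delta_H)(R)=R_{12}R_{13}$.

Thus $R$ is a unitary corepresentation of $\cL(H)$ in each leg. Such corepresentations come from spectral measures \cite[Theorem A.1]{NT}. So there are spectral measures $\mathsf P,\mathsf P'$ on $H$ with
\[
R=\int\lambda(h)\otimes d\mathsf P(h)=\int d\mathsf P'(h)\otimes\lambda(h).
\]
By the second formula, the operators $(\id\otimes\omega)(R)$, for normal functionals $\omega$, generate an abelian von Neumann algebra. By the first, this algebra contains $\lambda(h)$ for every $h\in\supp\mathsf P$. As $R$ commutes with all $\lambda(h)\otimes\lambda(h)$, the set $\supp\mathsf P$ is invariant under conjugation. It therefore generates an abelian normal subgroup of $H$. So $\supp\mathsf P=\{e\}$ and $R=1$.

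We have shown that $W_{12}W_{13}=W_{13}W_{12}$. Since $W$ is unitary, also $W_{13}W_{12}^*=W_{12}^*W_{13}$. Hence the entries of $W$ generate an abelian von Neumann algebra $L^\infty(\Omega)\subset\tM$. It is invariant under $\alpha$ and $\beta$, and is fixed pointwise by $G_i$.

\smallskip\noindent\emph{Step 3: conclusion.}
View $W$ as a measurable map from $\Omega$ to the Polish space of unitaries $\cE_\lambda\to L^2(H)$. The quotient of this space by the closed group $\lambda(H)$ is a standard Borel space with a Borel transversal. The image of $W$ in the quotient is fixed by $\beta$ and by $G_i$, so it is constant by \eqref{eq:erg1}. Hence $W(\omega)=\lambda(\psi(\omega))W_0$ for a unitary $W_0$ and a measurable map $\psi\colon\Omega\to H$.

By \eqref{eq:W}, we have $W_0\hat\lambda(y)W_0^*=\lambda(\theta_l(y))$ for a continuous homomorphism $\theta_l\colon G\to H$, and $\Psi_l(f)=f\circ\psi$ has the stated covariance. Let $T$ be the closure of $\theta_l(G)$. For $f\in C_c(H/T)$, the element $f(\psi T)$ is $G$-invariant and $\beta$-continuous, so it is a scalar. Thus $\psi T$ is a single point of $H/T$. It is fixed by the dense projection of $\G$, so $T=H$.

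Finally, let $x$ be a non-zero $\lambda$-section fixed by a simple factor $G_m$. Then $W^*x$ is a non-zero $G_m$-invariant vector in $L^2(\tcQ)\otimes\cE_\lambda$. If $\theta_l(G_m)$ were non-trivial, its closure would be a non-trivial normal subgroup, and so all of $H$. The representation of $G_m$ on $\cE_\lambda\cong L^2(H)$ would then be weakly mixing, and there would be no such vector.
\end{proof}

The closures of the groups $\theta_l(G_m)$ are commuting normal subgroups of $H_l$. So $\theta_l$ is non-trivial on exactly one simple factor, which we call $G_{s(l)}$. This factor is not tight in $H_l$. With the notation of Proposition~\ref{prop:tight}, we get $j(s(l))=l$ whenever Proposition~\ref{prop:comm} applies to $l$.

It applies to every $l$. Indeed, suppose that no factor is tight in $H_{l_0}$. Then $j(i)=l_0$ for all $i$. Choosing $l\ne l_0$, we see that the proposition applies to $l$, and that $l=j(s(l))=l_0$, which is absurd. Hence $\Psi_l$ is defined for all $l$, and $s$ is a permutation.

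\begin{lem}\label{lem:cross}
The ranges of $\Psi_1,\dots,\Psi_k$ commute.
\end{lem}

\begin{proof}
We induce the action $\beta$ as well. Let $\widehat\cM$ be the algebra of essentially bounded functions $F\colon G\to\tM$ with $F(hg)=\beta_g^{-1}(F(h))$. It carries the trace
\[
\widehat\Tr(F)=\int_{G/\G}\Tr(F(h))\,dh=\int_G\Tr(e_eF(h)e_e)\,dh\qquad(F\ge0),
\]
where $\Tr$ is the trace on $\tM$ with $\Tr(e_e)=1$. It is invariant under $\alpha$ and under the action of $H_1\times\dots\times H_k$ by left translation. For a Borel set $A\subset H_l$, define a projection in $\widehat\cM$ by $\widehat\Psi_l(A)(h)=\Psi_l(1_{h_l^{-1}A})$.

Fix $l$. Choose relatively compact Borel sets $A_m\subset H_m$ for $m\neq l$, and let $y$ be the product of the $\widehat\Psi_m(A_m)$ in some order. Then $y$ is fixed by $H_l$ and by $G_{s(l)}$. Consider the measure on $H_l\times H_l$ given by
\[
\mu(A\times A')=\big\|\widehat\Psi_l(A)\,y\,\widehat\Psi_l(A')\big\|_2^2 .
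\]
We have $\int_{H_m}\Psi_m(1_{h^{-1}A_m})\,dh=\operatorname{vol}(A_m)1$. Integrating $\widehat\Psi_l(A)yy^*\widehat\Psi_l(A)$ one variable at a time, starting from the middle, we find that the first marginal of $\mu$ is a finite multiple of Haar measure.

The measure $\mu$ is invariant under diagonal left translation by $H_l$. In the coordinates $(h,h^{-1}h')$ it is therefore the product of Haar measure with a finite measure $\mu_0$. It is also invariant under diagonal right translation by the dense subgroup $\theta_l(G_{s(l)})$, so $\mu_0$ is invariant under conjugation. A finite conjugation invariant measure on a connected non-compact simple Lie group with trivial center is concentrated at $e$ \cite{GMR}. Thus $\mu$ lives on the diagonal, and $y$ commutes with $\widehat\Psi_l$.

Letting all but one of the sets $A_m$ increase to $H_m$, we see that $\widehat\Psi_m$ commutes with $\widehat\Psi_l$. On compactly supported continuous functions both depend continuously on $h$, so we may evaluate at $h=e$.
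\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
By Lemma~\ref{lem:cross}, the $\Psi_l$ combine to a non-degenerate $*$-homomorphism $\Psi\colon C_0(G)\to\tM$. Put $\theta=(\theta_l)_l$. Since $\alpha_y\Psi(f)=\Psi(f(\,\cdot\,\theta(y)))$, each $\Psi(f)$ is a norm continuous function from $G$ to $\cM$. Evaluation at $e$ gives a $*$-homomorphism $\Psi_0\colon C_0(G)\to\cM$. We have $\Psi(f)(x)=\Psi_0(f(\,\cdot\,\theta(x)^{-1}))$, so $\Psi_0$ is non-degenerate, and
\[
\beta_g\Psi_0(f)=\Psi_0(f(g^{-1}\,\cdot\,)),\qquad\alpha_\gamma\Psi_0(f)=\Psi_0(f(\,\cdot\,\theta(\gamma)))\qquad(g,\gamma\in\G).
\]
The abelian von Neumann algebra $\cA\subset\cM$ generated by $\Psi_0$ is thus invariant under $\alpha$ and $\beta$.

From now on we regard the $e_g$ as projections in $\cM$. A fundamental domain for $\G\backslash G$ gives a projection $e''\in\cA$ with $\sum_g\beta_g(e'')=1$. Then
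\[
\Tr(e'')=\sum_g\Tr(e''\beta_g(e_e))=\sum_g\Tr(\beta_g^{-1}(e'')e_e)=1 .
\]
As $\cM$ is a factor, there is a partial isometry $v$ from $e_e$ to $e''$. The sum $\sum_g\beta_g(v)$ is a unitary of $\cQ$. After conjugating $\pi$ and $\cA$ by it, we may assume that $\cA$ contains all $e_g$. Then $\cA^\beta\subset\cQ\cap\{e_g\}'=1\otimes Q$. Writing $\cA^\beta=1\otimes A$, we get $\cA=\ell^\infty(\G)\ot A$.

Write $\pi(\gamma)=\sum_gu_g\otimes y_g$. The projection $\alpha_\gamma(e_e)\in\cA$ has matrix entries $y_gy_h^*$. So $y_gy_h^*=0$ for $g\ne h$, and $p_g(\gamma)=y_gy_g^*$ is a projection in $A$. These projections sum to $1$, because $\pi(\gamma)$ is unitary. Hence $r(\gamma)=\sum_gy_g$ is a unitary, and
\[
\pi(\gamma)=\Big(\sum_gu_g\otimes p_g(\gamma)\Big)(1\otimes r(\gamma)).
\]
The first factor commutes with $1\otimes A$, and $\pi(\gamma)$ normalizes $1\otimes A$. So $r(\gamma)$ normalizes $A$. Multiplying two such expressions and summing the Fourier coefficients shows that $r$ is a homomorphism.
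\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:crossed} and Corollary \ref{cor:FIT}}

From now on $\G<G$ is as in Theorem~\ref{thm:main}, and $M=\cL(\G)$. We use character rigidity in the following form: a conjugation invariant positive definite function $\phi$ on $\G$ with $\phi(e)=1$ is either $\delta_e$, or its GNS representation has a non-zero finite dimensional subrepresentation. When $G$ has property (T) this follows from \cite{Pet}. In general it follows from Margulis' arithmeticity theorem \cite{Mar} and \cite[Theorem A]{BBHP}, by which $\G$ has only countably many extreme characters, all finite dimensional except $\delta_e$.

\begin{prop}\label{prop:dich}
Let $\pi$ be an irreducible coupling, with $Q$ a factor. Then at least one of the following holds.
\begin{enumerate}
\item The representation $(\gamma,g)\cdot\xi=\pi(\gamma)\xi(u_g^*\otimes1)$ of $\G\times\G$ on $L^2(\cQ)$ is contained in a multiple of the regular representation.
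\item There is a $\pi(\G)''$-central state on $M\ot\bB(L^2Q)$.
\end{enumerate}
\end{prop}

\begin{proof}
Both statements are unaffected by conjugating $\pi$ by a unitary of $\cQ$. So we may assume that $\pi$ has the form given in Theorem~\ref{thm:classical}. The function
\[
\phi(\gamma)=\|E_A(r(\gamma))\|_2^2=\Tr\big(e_A\,r(\gamma)e_Ar(\gamma)^*\big)
\]
is conjugation invariant. It is the coefficient of $e_A$ in the representation $\Ad r$ on $L^2\langle Q,e_A\rangle$.

Suppose that $\phi=\delta_e$. Then the elements $p_g(\gamma)r(\gamma)$, $(\gamma,g)\in\G\times\G$, are pairwise orthogonal in $L^2(Q)$ and have norm at most one. For $y\in Q$, the coefficient of the vector $1\otimes y$ is $(\gamma,g)\mapsto\tau(p_g(\gamma)r(\gamma)yy^*)$. It is square summable by Bessel's inequality, so the cyclic representation of $1\otimes y$ is contained in the regular one. These vectors generate $L^2(\cQ)$, and (1) follows.

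Otherwise, the closed span of the elements $r(\gamma)e_Ar(\gamma)^*$ contains a non-zero finite dimensional invariant subspace. Let $(\xi_n)$ be an orthonormal basis of that subspace. The $\xi_n$ commute with $A$, so the non-zero positive element $T=\sum_n\xi_n\xi_n^*\in L^1\langle Q,e_A\rangle$ commutes with $A$ and with $r(\G)$. Thus $1\otimes T$ commutes with $\pi(\G)$, and it defines a normal $\pi(\G)''$-central state on $M\ot\langle Q,e_A\rangle$. Averaging over the right action of the abelian group $\mathcal U(A)$ gives a conditional expectation from $M\ot\bB(L^2Q)$ onto this algebra. Composing the two yields (2).
\end{proof}

Like Margulis' argument, the next proof consists of a property (T) half and an amenability half.

\begin{proof}[Proof of Theorem~\ref{thm:crossed}]
Assume that $B$ is infinite dimensional. Since $M^t$ is a factor, $\L$ acts ergodically on the center of $B$. So $B$ is either diffuse or atomic, and in the atomic case it would be finite dimensional. Hence $B$ is diffuse, and we use the notation of Section~\ref{sec:cp}.

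\smallskip\noindent\textbf{Property (T) half.} We show that $\L$ is not amenable. Let $M$ act on $\cH=L^2(M)\otimes\ell^2\L$ by $\Delta(x)$ on the left and by $x\otimes1$ on the right. This bimodule is spanned by the cyclic bimodules of the vectors $\hat1\otimes\delta_h$, each of which is isomorphic to $L^2\langle M,e_{M_e}\rangle$. For $\xi\in\ell^2\L$ and $x\in M$ we have
\[
\|\Delta(x)(\hat1\otimes\xi)-(\hat1\otimes\xi)x\|^2=\sum_h\|P_h\hat x\|^2\,\|\lambda_h\xi-\xi\|^2 .
\]
If $\L$ were amenable, the representation of $\G$ on $\cH$ would therefore have almost invariant vectors, and so would the induced representation of $G$. A simple factor with property (T) would then fix a non-zero vector. By Proposition~\ref{prop:cont} and Remark~\ref{rem:induce}, $\cH$ would contain an $M$-central unit vector. This gives a normal $\Delta(M)$-central state on $M\ot\bB(\ell^2\L)$, and $\L$ would be finite by Lemma~\ref{lem:central}(2).

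\smallskip\noindent\textbf{Amenability half.} Let $\L_0$ be the amenable radical of $\L$. Replace $B$ by $B\rtimes\L_0$ and $\L$ by $\L/\L_0$. Then $B$ is still diffuse, and $\L$ is non-amenable and icc. By Proposition~\ref{prop:coupling}, we may apply Proposition~\ref{prop:dich} to $\pi(\gamma)=\Delta(u_\gamma)$.

Alternative (1) says that $L^2(\cQ)$, with the actions $\Delta(x)$ on the left and $x\otimes1$ on the right, is contained in a multiple of the coarse $M$-bimodule. This is impossible, because the vector $\hat1$ is central for the diffuse algebra $M_e=pBp$. So alternative (2) holds, and $\L$ is amenable by Lemma~\ref{lem:central}(2). This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N\subset M$ be an infinite dimensional regular subfactor. Put $P=N'\cap M$ and $B=N\vee P\cong N\ot P$. Let $\L$ be the quotient of the normalizer of $N$ by $\mathcal U(N)\mathcal U(P)$, and choose representatives $v_h$, $h\in\L$, with $v_e=1$. They normalize $N$ and $P$. For $h\ne e$, the automorphism $\Ad v_h$ of the factor $N$ is outer. The slices of $E_B(v_h)$ in $N$ intertwine it with the identity, so $E_B(v_h)=0$. Hence $\L$ is countable and $M=B\rtimes\L$ is a cocycle crossed product. By Theorem~\ref{thm:crossed}, $\L$ is finite, of order $n$ say.

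The group $\L$ acts ergodically on the center of $P$, so $P$ is either finite dimensional or diffuse. In the first case $N$ has finite index and we are done. We assume that $P$ is diffuse and derive a contradiction, by exchanging the two copies of $P$ in $B\ot B$.

Let $\pi_0\colon M\to B\otimes\mathbb M_n(\bC)$ be the embedding $\pi_0(x)=[E_B(v_h^*xv_{h'})]_{h,h'}$. Let $\varphi$ be the automorphism of $B\ot B=N\ot P\ot N\ot P$ that exchanges the two copies of $P$. With $Q=\mathbb M_n(\bC)\otimes\mathbb M_n(\bC)$, we obtain a normal embedding
\[
\pi=(\varphi\otimes\id)\circ(\pi_0\otimes\pi_0)\colon M\ot M\to(M\ot M)\ot Q .
\]
As a representation of $\G\times\G$ on $\ell^2(\G\times\G)\otimes\bC^{n^2}$, it is contained in a multiple of the regular representation. So it is a coupling for the lattice $\G\times\G<G\times G$. By Proposition~\ref{prop:tight}, the simple factor $G_1\times\{e\}$ is tight in $G\times\{e\}$ or in $\{e\}\times G$. We treat the second case. The first is the same with $N$ and $P$ interchanged.

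Let $x$ be a non-zero invariant section, and let $C$ be a fundamental domain for $\G\backslash G$. The positive element $y=x^*(1\otimes1_C)x$ is fixed by $G_1\times\{e\}$ and by $\beta(\G\times\{e\})$, and its $\beta(\{e\}\times\G)$-translates sum to $x^*x$. So $y$ is a non-zero element of finite trace in
\[
L^\infty(G/\G\times G/\G)\ot M\ot\bB(\ell^2\G)\ot Q .
\]
Let $\cH=L^2(M\ot\bB(\ell^2\G)\ot Q)$, viewed as an $M$-bimodule through $a\mapsto\pi(a\otimes1)$. The representation of $G\times\{e\}$ on the $L^2$-space of the displayed algebra is a multiple of the representation induced from $\cH$. By Remark~\ref{rem:induce}, $\cH$ has a non-zero continuous vector.

The bimodule $\cH$ is a multiple of $L^2(M)\otimes_B\cH_0\otimes_BL^2(M)$, where $\cH_0=L^2(M)\otimes L^2(\bB(\ell^2\G))$, with $N$ acting on the first leg and $P$ on the second. The first leg is a sum of copies of the $N$-bimodules $v_hL^2(N)$, and the second leg is a coarse $P$-bimodule. Hence $\cH_0$ embeds into a multiple of $\bigoplus_hv_hL^2(B)\otimes_NL^2(B)=L^2(M)\otimes_NL^2(B)$. As an $M$-$N$-bimodule, $L^2(M)\otimes_BL^2(M)$ is a sum of $n$ copies of $L^2(M)$. It follows that $\cH$ embeds into a multiple of $L^2(M)\otimes_NL^2(M)=L^2\langle M,e_N\rangle$.

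By Proposition~\ref{prop:cont}, the continuous vector is $M$-central. But $\cH$ is a coarse $P$-bimodule and $P$ is diffuse, so $\cH$ has no non-zero $P$-central vector. This is the desired contradiction.
\end{proof}

For the corollary we use the following case of \cite[Theorem 1.2]{OAIb}, whose proof depends on \cite{OAIa}. Let $\G$ be an icc lattice in a finite product of connected non-compact simple Lie groups with trivial center and property (T). If $\cL(\G)^t\cong\cL_\omega(\L)^s$ for a countably infinite icc group $\L$, a scalar $2$-cocycle $\omega$ on $\L$, and $s,t>0$, then $s=t$.

\begin{proof}[Proof of Corollary~\ref{cor:FIT}]
Suppose that $M^t=B\rtimes\L$ with $\L$ infinite. By Theorem~\ref{thm:crossed}, $B$ is finite dimensional. Since $M$ is not amenable, neither is $\L$. So the quotient of $\L$ by its amenable radical $\L_0$ is an infinite icc group. Applying Theorem~\ref{thm:crossed} again, we see that $B\rtimes\L_0$ is finite dimensional. We may therefore assume that $\L$ is icc.

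The group $\L$ permutes the minimal central projections of $B$ transitively. Let $z$ be one of them, with stabilizer $\L_1$, and write $Bz\cong\mathbb M_m(\bC)$. The subgroup $\L_1$ has finite index, so it is icc. It acts on $Bz$ by inner automorphisms, so $zM^tz\cong\mathbb M_m(\bC)\otimes\cL_\omega(\L_1)$ for a scalar $2$-cocycle $\omega$. Hence $M^t\cong\cL_\omega(\L_1)^{s}$ with $s=m[\L:\L_1]$. By the theorem quoted above, $t=s$ is an integer.
\end{proof}

\end{document}
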